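# Classification and dispersive rigidity of integrable hierarchies in tau-function form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Basalaev, Dunin-Barkowski and Natanzon associated to a stabilizing family of Frobenius manifolds a hierarchy expressing all second derivatives of a function $f$ through the derivatives $\partial_1\partial_\alpha f$. We classify all compatible hierarchies of this form whose symbol algebra is the coordinate ring of a reduced affine variety without isolated points. The nonlinear ones are built from generalized Jacobian and Prym period loci. In every genus we construct a dispersive deformation to all orders. When a natural bidifferential has nowhere vanishing leading coefficient, we classify all dispersive deformations. In particular, KP is the only nontrivial deformation of dispersionless KP in this form. We also obtain a classification for finitely many times, including a local characterization of the Jacobian locus.

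## 1. Introduction

### 1.1 Setting

Let $A$ be the complex vector space of time directions, with a distinguished vector $1$. Write $\partial=\partial_1$ and $p_a=\partial\partial_af$. The hierarchies of [BDN] have the form

$$\partial_a\partial_bf=R(a,b),\qquad R(1,a)=p_a. \tag{1}$$

Here $R$ is symmetric and bilinear, and

$$R(a,b)=\sum_{m\ge1}\frac1{m!}\langle p^{\otimes m},R_m(a,b)\rangle$$

with symmetric tensors $R_m(a,b)\in A^{\otimes m}$.

More generally, a *differential series* $Q$ has symmetric symbols $Q_m\in A^{\otimes m}[[k_1,\dots,k_m]]$, $m\geq1$, where $\bigotimes_i a_ik_i^{j_i}$ stands for $\prod_i\partial^{j_i}p_{a_i}$. We call $m$ the *degree* and $\sum j_i$ the *order*. The dispersion parameter is restored by $k_i\mapsto\hbar k_i$.

Let $D_c$ be the derivation commuting with $\partial$ such that $D_cp_a=\partial R(a,c)$. System (1) is a *hierarchy* if it is compatible, that is, if $D_cR(a,b)$ is symmetric in $a,b,c$. It is *dispersionless* if it has order zero. A *deformation* of a dispersionless hierarchy $R^0$ is a hierarchy whose part of order zero is $R^0$. Two deformations are *equivalent* if they are related by a normal Miura transformation $f\mapsto f+Q$, where $Q$ is a differential series.

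In the dispersionless case put $a*_pb=dR(a,b)|_p$. Then $D_cR(a,b)=\langle\partial p,(a*_pb)*_pc\rangle$, so compatibility means that $*_p$ is associative (compare [KM]). In particular, $ab=R_1(a,b)$ makes $A$ a commutative unital algebra, the *symbol algebra*.

**Standing assumption.** $A=\mathbb C[Y]$, where $Y$ is a reduced affine variety, possibly reducible, without isolated points.

We regard $A^{\otimes m}$ as functions on $Y^m$ and write $a_{ij}=a(y_i)-a(y_j)$. The diagonal of $Y^2$ is $\Delta$. On a smooth curve, a symmetric function

$$\beta=\Lambda(z_1)(z_1-z_2)^{-2}+O\big((z_1-z_2)^{-1}\big)$$

has a *leading coefficient* $\Lambda=\Lambda(z)\partial_z^{\otimes2}$.

### 1.2 Results

**Theorem A (classification).**

(a) For every dispersionless hierarchy there is a unique symmetric regular function $\beta$ on $Y^2\setminus\Delta$, its *kernel*, such that $R_2(a,b)=-\beta\,a_{12}b_{12}$. The kernel determines the hierarchy:

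$$R_m(a,b)=\sum_{\pi\in S_m}a(y_{\pi1})\,b_{[m]}(y_{\pi1},\dots,y_{\pi m}), \tag{2}$$

where $b_{[1]}=b$ and

$$b_{[m]}(y_1,\dots,y_m)=\beta(y_1,y_2)\big[b_{[m-1]}(y_2,y_3,\dots,y_m)-b_{[m-1]}(y_1,y_3,\dots,y_m)\big].$$

(b) If $Y$ is normal, the kernels that occur are exactly those with at most a double pole on the diagonals of the one-dimensional components. In general, the hierarchy is the restriction of a hierarchy on the normalization of $Y$.

(c) Adding a symmetric $\kappa\in A\otimes A$ to $\beta$ replaces the Hessian $\tau$ of $f$ by $\tau(1-\kappa\tau)^{-1}$. This is the linear symplectic change $t\mapsto t-\kappa\nabla f$. Up to such changes, a hierarchy on a normal $Y$ is a direct sum over the components. On components of dimension at least two it is linear. On a curve it is classified by $\Lambda\in H^0(Y,T_Y^{\otimes2})$, which is arbitrary.

(d) Let $Y$ be a smooth irreducible curve and $\Lambda\ne0$. For an exhausting sequence of finite-dimensional subspaces $V\subset A$, the image of $p\mapsto R(p)|_{V\times V}$ is symplectically equivalent to a period locus, as defined in Section 5. It is of Jacobian (Whitham) type if $\Lambda$ is a square, and of Prym type otherwise.

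The authors of [BDN] hoped for further series containing the $E_6,E_7,E_8$ manifolds. Under the standing assumption, no positively graded series can give a new nonlinear hierarchy.

**Corollary.** Let $A=\bigoplus_{j\ge0}A_j$ with $A_0=\mathbb C$. Suppose a nonlinear dispersionless hierarchy is homogeneous when $\partial_a\partial_bf$ has weight $\deg a+\deg b+w$, with $w>0$. Then, up to a linear change of times, it is dispersionless KP or dispersionless BKP.

The next theorem addresses the $\hbar$-deformation problem of [BDN, §1.3].

**Theorem B (existence and rigidity).** Let $R^0$ be a dispersionless hierarchy on a smooth irreducible affine curve.

(a) It has explicit deformations $R^\lambda$, $\lambda\in\mathbb C$, with

$$R^\lambda_1(a,b)=ab-\frac{\lambda k^2}{12}\Lambda(da,db)+O(k^4).$$

(b) If $\Lambda$ has no zeros, every deformation of $R^0$ is equivalent to exactly one $R^\lambda$.

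Dispersionless KP has $A=\mathbb C[x]$ and $\beta=(x_1-x_2)^{-2}$. The KP hierarchy is a deformation of it in our sense [NZ]. In the basis $1,x,x^2$ its first equation is

$$f_{22}=f_{13}-\tfrac12f_{11}^2-\tfrac1{12}f_{1111},$$

so it has $\lambda=1$. Hence **every deformation of dispersionless KP is either trivial or equivalent to KP with rescaled $\hbar$.** No Lax pair, Hamiltonian structure, scaling symmetry or parity in $\hbar$ is assumed.

A system with finitely many times has the form $\operatorname{Hess}f\in X$, for a submanifold $X$ of the space of symmetric matrices.

**Theorem C (finite systems).** Let $X$ be a connected complex submanifold of the symmetric $n\times n$ matrices. Suppose its conormal space at each $x$ is the space of quadrics containing a curve $C_x\subset\mathbb P^{n-1}$. Suppose the $C_x$ form a holomorphic family of smooth connected curves of genus $g$, embedded by complete linear systems $L_x$, and that either

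- $\deg L_x\ge2g+3$, or
- the $C_x$ are canonical curves of Clifford index at least $3$.

Then every germ of $X$ is $Sp(2n,\mathbb C)$-equivalent to a linear subspace or to a period locus. If the curves are canonical and not all isomorphic, every germ of $X$ is equivalent to a germ of the Jacobian locus.

### 1.3 Previous results and scope

The stabilization construction was carried out for types $A,B,D$ in [BDN] and for genus-zero Hurwitz spaces by Basalaev [B]; see also Ma [M]. These works identify examples. Whitham hierarchies of arbitrary genus are due to Krichever [K], and Odesskii [O] proved their integrability by hydrodynamic reductions.

Classification results were known for hydrodynamic chains [P, OS] and for one Hessian equation in three variables [FHK, S]. Cléry and Ferapontov [CF] identified the generic integrable equation of the latter kind with the genus-three hyperelliptic locus. In these classifications the characteristic curve is rational. Theorems A and C allow every genus.

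Dispersive versions of the genus-zero Whitham hierarchies are known [TT, SB]. Ferapontov and Moro [FM] recover the KP equation perturbatively by requiring all hydrodynamic reductions to deform. For one field in $1+1$ dimensions, Hernández Iglesias [H] recently proved Hodge universality at nonzero dispersion. I know of no earlier all-orders classification of deformations of dispersionless KP.

Our proofs use Hirota's form of soliton solutions, the resonance idea of Zakharov and Schulman [ZS], and the Schiffer–Rauch variational formulas. The kernel in Section 6 is the analogue of the bidifferential describing the second fundamental form of the Jacobian locus [CFG].

We do not treat nonreduced symbol algebras. Theorem B(b) does not cover dispersionless BKP, for which $\Lambda$ has a zero. The type $D$ system of [BDN] leaves one second derivative unspecified, so it is not literally of the form (1). All deformations are formal.

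## 2. Dispersionless hierarchies

We prove Theorem A(a)–(c) and the corollary.

### 2.1 The quadratic terms determine the hierarchy

Suppose two hierarchies agree in degrees below $m\ge2$, and let $\delta$ be their difference in degree $m$. The terms of degree $m-1$ in the associativity equations give

$$\delta(ab,c)+c(y_1)\delta(a,b)=\delta(a,bc)+a(y_1)\delta(b,c).$$

The values of $\delta$ are symmetric functions, so we may replace $y_1$ by any $y_i$. Subtracting two such equations gives $c_{ij}\delta(a,b)=a_{ij}\delta(b,c)$. Therefore

$$c_{ij}^2\,\delta(a,b)=a_{ij}b_{ij}\,\delta(c,c). \tag{3}$$

For $m=2$, compare $R$ with the linear hierarchy $R(a,b)=p_{ab}$. By (3), the functions $-R_2(c,c)/c_{12}^2$ glue to the required kernel on $Y^2\setminus\Delta$.

For $m\ge3$, take distinct $y_1,y_2,y_3$ and choose $c$ with $c_{12}=1$ and $c_{13}=0$. Equation (3) for the pair $(1,3)$, with $a_{13}b_{13}\neq0$, gives $\delta(c,c)=0$ at this point. For the pair $(1,2)$ it then gives $\delta(a,b)=0$ for all $a,b$. Such points are dense, so $\delta=0$. Thus the kernel determines the hierarchy.

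### 2.2 Existence

Let $Y$ be normal and let $\beta$ be as in (b). By induction, $b_{[m]}$ has at most simple poles along the diagonal divisors, because the bracket in its definition vanishes on $y_1=y_2$. A symmetric function cannot have a simple pole along such a divisor. By normality, (2) is regular.

To prove compatibility, take distinct points $y_1,\dots,y_N$, with evaluation functionals $\xi_i\in A^*$, and commuting variables $u_i$ with $u_i^2=0$. Evaluate at $p=\sum u_i\xi_i$. Such evaluations determine a series $Q$, since the coefficient of $u_1\cdots u_N$ is $Q_N(y_1,\dots,y_N)$.

Let $\mathsf B$ be the matrix with entries $\beta_{ij}=\beta(y_i,y_j)$ and zero diagonal. Put

$$U=\operatorname{diag}(u_i),\qquad \Psi=\operatorname{diag}\Big(1+\sum_{j\neq i}\beta_{ij}u_j\Big),\qquad E=U\Psi^{-1}=\operatorname{diag}(\epsilon_i).$$

The $\epsilon_i$ are again square-zero generators. The recursion for $b_{[m]}$ iterates the operator $(Mb)_i=\sum_j\beta_{ij}u_j(b_j-b_i)$, and $1-M=\Psi-\mathsf BU$. Identifying $a,b$ with their columns of values, we get

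$$R(a,b)=a^TU(1-M)^{-1}b=a^TE(1-\mathsf BE)^{-1}b.$$

In other words, $R(p)$ is the *path sum*

$$\tau_\beta=\sum_{r\ge1}\ \sum_{i_1,\dots,i_r\text{ distinct}}\epsilon_{i_1}\cdots\epsilon_{i_r}\,\beta_{i_1i_2}\cdots\beta_{i_{r-1}i_r}\ \xi_{i_1}\otimes\xi_{i_r}. \tag{4}$$

Hence $R$ is symmetric. Also $R(a,1)=p_a$, since $1_{[m]}=0$ for $m\ge2$.

Add a further point $y_0$. Cutting paths at the new vertex shows that (4) changes by $\epsilon_0\,\xi\otimes\xi$, where $\xi=\xi_0+O(\epsilon)$. The coefficient of $\epsilon_0$ in the identity $\tau_\beta=R(\tau_\beta(1,\cdot))$ is

$$\xi(a)\xi(b)=\xi(1)\,\xi(a*_pb).$$

So $\xi/\xi(1)$ is multiplicative and kills every associator of $*_p$. The lowest term in $\epsilon$ of an associator therefore vanishes at a general $y_0$, and hence is zero. This proves compatibility. Formula (2) gives $R_1(a,b)=ab$ and $R_2(a,b)=-\beta a_{12}b_{12}$.

### 2.3 Normalization and symplectic changes

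For arbitrary $Y$, pull the kernel back to the square of the normalization $\widetilde Y$. Pairs of distinct points with the same image have codimension at least two. The formula $\beta=-R_2(c,c)/c_{12}^2$ bounds the pole order on diagonal divisors by two. Thus §2.2 gives a hierarchy $\widetilde R$ on $\widetilde Y$. The induction in §2.1 applies unchanged to $R(a,b)-\widetilde R(a,b)$ for $a,b\in A$, and shows that it vanishes. This proves (a) and (b).

Expanding (4) gives

$$\tau_{\beta+\kappa}=\tau_\beta+\tau_\beta\kappa\tau_\beta+\cdots=\tau_\beta(1-\kappa\tau_\beta)^{-1}. \tag{5}$$

If $Y$ is normal, $\beta$ is regular on products of different components and on squares of components of dimension at least two. It can therefore be removed there. On a curve, two kernels with the same $\Lambda$ differ by a symmetric function with at most a simple pole, hence by a regular function. Every $\Lambda$ occurs, because $Y^2$ is affine and $\mathcal O(2\Delta)|_\Delta=T_Y^{\otimes2}$. This proves (c).

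### 2.4 Proof of the corollary

The kernel has degree $-w<0$, so it vanishes on every component of $\widetilde Y^2$ on which it is regular. As $\beta\ne0$, some component of $\widetilde Y$ is a line $\operatorname{Spec}\mathbb C[x]$ on which $\beta=h/(x_1-x_2)^2$, with $h\neq0$ symmetric and homogeneous of degree less than two. After rescaling $x$, we have $h=1$ or $h=x_1+x_2$.

In both cases $\beta(x,0)\ne0$. All components of $Y$ pass through the vertex, so a second component would force $\beta(x,0)=0$. Thus $A$ is a graded subalgebra of $\mathbb C[x]$. If $x^r\in A$ with $r\ge2$, then

$$R_2(x^r,x^r)=-h\cdot(x_1^{r-1}+x_1^{r-2}x_2+\dots+x_2^{r-1})^2\in A\otimes A$$

contains a monomial linear in $x_1$. Hence $A=\mathbb C[x]$.

There are therefore exactly two hierarchies, with $w=2\deg x$ and $w=\deg x$. The type $A$ and type $B$ hierarchies of [BDN] satisfy the hypotheses with these weights, and they are dispersionless KP and BKP. ∎

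## 3. Construction of the dispersive deformation

### 3.1 Waves

Given covectors $\theta_i$ on $A$, introduce commuting symbols with

$$\epsilon_i^2=0,\qquad\partial_a\epsilon_i=\theta_i(a)\epsilon_i.$$

Write $\epsilon_S=\prod_{i\in S}\epsilon_i$. For a symbol $Q_m$, let $Q_m\langle\theta_1,\dots,\theta_m\rangle$ be the result of replacing $ak_i^j$ in the $i$-th factor by $\theta_i(1)^{j+1}\theta_i(a)$. This is the coefficient of $\epsilon_1\cdots\epsilon_m$ in $Q$ evaluated on $\epsilon_1+\dots+\epsilon_m$.

The operator $\mathcal D=(\sqrt\Lambda\,\partial_z)^2=\Lambda\partial_z^2+\frac12\Lambda'\partial_z$ is globally defined and regular on $Y$. Put

$$\mathcal S_k=\sum_{j\ge0}\frac{k^{2j}\mathcal D^j}{4^j(2j+1)!},\qquad \theta_i(a)=k_i(\mathcal S_{k_i}a)(y_i),$$

$$G_{ij}=\exp\big(k_ik_j(\mathcal S_{k_i}\otimes\mathcal S_{k_j})\beta(y_i,y_j)\big),\qquad f_N=\log\sum_{S\subset\{1,\dots,N\}}\epsilon_S\prod_{\substack{i<j\\ i,j\in S}}G_{ij}.$$

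We construct the unique system (1) solved by all the $f_N$.

Suppose $R_1,\dots,R_{N-1}$ have been found so that $f_{N-1}$ is a solution. Let $E_N(a,b)$ be the coefficient of $\epsilon_1\cdots\epsilon_N$ in $\partial_a\partial_bf_N-R_{<N}(a,b)[f_N]$. It is a symmetric power series in the $k_i$ whose coefficients are regular off the diagonals. We need

$$k_1^2\cdots k_N^2\,(\mathcal S_{k_1}\otimes\dots\otimes\mathcal S_{k_N})R_N=E_N.$$

Since $\mathcal S_k$ is invertible, it suffices to show that $E_N$ is divisible by each $k_i^2$ and has no poles. Both are clear for $N=1$. Let $N\geq2$.

### 3.2 Divisibility

Write $G_{iN}=1+k_Ns_i+O(k_N^2)$. Then

$$f_N=f_{N-1}+\epsilon_N+\epsilon_Nk_N\sum_{i<N}s_i\epsilon_i\frac{\partial f_{N-1}}{\partial\epsilon_i}+O(k_N^2).$$

Also $\theta_N=O(k_N)$. So, modulo $k_N^2$, the second and higher derivatives of $f_N$ are those of $f_{N-1}$ with $\epsilon_i$ multiplied by the constant $1+\epsilon_Nk_Ns_i$. That rescaled function is a solution. Hence $k_N^2$ divides $E_N$.

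### 3.3 Regularity

If $\Lambda=0$ there are no poles. Otherwise work at a general point of the divisor $y_1=y_2$, in the completed local ring in the variables $y_i,k_i$. Choose local coordinates with $\Lambda=\partial_z^{\otimes2}$ and put $z_i^\pm=z_i\pm k_i/2$. Then

$$\theta_i(a)=\int_{z_i^-}^{z_i^+}a\,dz,\qquad \log G_{ij}=\int_{z_i^-}^{z_i^+}\!\!\int_{z_j^-}^{z_j^+}\beta\,dz\,dz'.$$

In particular,

$$G_{12}=\frac{(z_1^+-z_2^+)(z_1^--z_2^-)}{(z_1^+-z_2^-)(z_1^--z_2^+)}\cdot(\text{unit}).$$

The factor $G_{12}$ occurs only together with $\epsilon_1\epsilon_2$. Thus $E_N=E'+G_{12}E''$ with $E',E''$ regular. Here $E''$ is the top error coefficient for the function with $N-1$ waves in which waves $1,2$ are replaced by a single wave, with covector $\theta_1+\theta_2$ and interaction factors $G_{1j}G_{2j}$.

On either divisor $z_1^+=z_2^-$ or $z_1^-=z_2^+$, the two intervals concatenate. This function is then an instance of $f_{N-1}$, so $E''=0$ there. By unique factorization, the denominator of $G_{12}$ divides $E''$. Hence $E_N$ is regular.

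### 3.4 Proof of Theorem B(a)

A differential series vanishing on all $f_N$ is zero, as one sees from its term of lowest degree. Therefore $R(1,a)=p_a$. Likewise $D_cR(a,b)$ is symmetric, since it evaluates to $\partial_a\partial_b\partial_cf_N$.

The first step of the construction gives

$$R_1(a,b)=\mathcal S_k^{-1}(\mathcal S_ka\cdot\mathcal S_kb)=ab-\frac{k^2}{12}\Lambda(da,db)+O(k^4).$$

With $\Theta=\theta_1+\theta_2$, the second gives

$$E_2=(G_{12}-1)\big(\Theta(a)\Theta(b)-R_1(a,b)\langle\Theta\rangle\big)=-k_1^2k_2^2\,\beta\,a_{12}b_{12}+\cdots.$$

By Theorem A, the dispersionless limit is $R^0$.

Replacing every $k_i$ by $-k_i$ fixes $G_{ij}$ and changes the sign of $\theta_i$. By uniqueness of the construction, only even orders occur in $R$. Multiplying its part of order $2j$ by $\lambda^j$ defines $R^\lambda$. ∎

## 4. Rigidity

Assume that $\Lambda$ has no zeros. Theorem B(b) follows from its infinitesimal version.

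**Proposition 1.** Let $R=R^0+\eta\dot R$ be a hierarchy over $\mathbb C[\eta]/(\eta^2)$, with $\dot R$ of order $n\ge1$. If $n=1$, then $\dot R=0$. If $n\ge2$, then $\dot R$ is removed by a transformation $f\mapsto f+\eta Q$ with $Q$ of order $n-2$, except that for $n=2$ a multiple of the order-two part of $R^1$ may remain.

Indeed, if two deformations agree in orders below $n$, their difference in order $n$ is such an $\dot R$. We choose $\lambda$ at order two and remove the remaining differences successively. The transformations converge formally. The number $\lambda$ is an invariant because Miura transformations preserve $R_1$: their linear parts have constant coefficients and so preserve the linearized equations.

We now prove the proposition.

### 4.1 Wave solutions

Let $a*_kb=R_1(a,b)$, with the symbol variable equal to $k$. Compatibility in degree one says that $*_k$ is associative. As $A$ is smooth, its commutative square-zero extensions split. Thus

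$$\dot R_1(a,b)=k^n\big(a\,\phi b+b\,\phi a-\phi(ab)\big)$$

for a linear map $\phi:A\to A$ with $\phi(1)=0$.

For a covector $\Theta$ with $K=\Theta(1)$, put

$$P_\Theta(a,b)=\Theta(a)\Theta(b)-K\,\Theta(a*_Kb).$$

For $\sigma=(y,k)\in Y\times\mathbb C$, put

$$\theta_\sigma(a)=k\,a(y)+\eta k^{n+1}(\phi a)(y).$$

Then $P_{\theta_\sigma}=0$. Conversely, if $K$ is invertible and $P_\Theta=0$, then $K^{-1}\Theta\circ(1-\eta K^n\phi)$ is a character of $A$, so $\Theta$ has the form $\theta_{(y,K)}$.

Write $\theta_i=\theta_{\sigma_i}$. For $\Theta=\theta_1+\dots+\theta_N$,

$$P_\Theta(a,b)\equiv-\sum_{i<j}k_ik_j\,a_{ij}b_{ij}\pmod\eta. \tag{6}$$

For $N\ge3$, the common zeros of the functions (6) have codimension at least two. Indeed, at distinct points $y_i$ their vanishing forces all $k_ik_j=0$, and they do not all vanish at a general point of a diagonal.

**Lemma 2.** Suppose $f=\sum_{S\ne\emptyset}B_S\epsilon_S$ satisfies

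$$\partial_a\partial_bf-R(a,b)[f]=\delta(a,b)\,\epsilon_1\cdots\epsilon_N,\qquad N\ge2.$$

Then $\delta$ is a multiple of $P_\Theta$, with coefficient rational in the $\sigma_i$.

*Proof.* Differentiating and using compatibility shows that

$$\Theta(c)\delta(a,b)+K\delta(a*_Kb,c)$$

is symmetric in $a,b,c$. Both $\delta$ and $P_\Theta$ vanish when an argument is $1$, so it suffices to consider $a,b,c,d\in\ker\Theta$. Write $*_K$ as juxtaposition. Symmetry for the triple $(ab,c,d)$ gives

$$K\delta(abc,d)=K\delta(abd,c)=K\delta(ab,cd)+\Theta(ab)\delta(c,d).$$

So $\delta(abc,d)$ is totally symmetric, and $\Theta(ab)\delta(c,d)=\Theta(cd)\delta(a,b)$. This says $P_\Theta(a,b)\delta(c,d)=P_\Theta(c,d)\delta(a,b)$. By (6), some $P_\Theta(a,b)$ is invertible as a rational function. ∎

Adding $B\epsilon_1\cdots\epsilon_N$ to $f$ adds $BP_\Theta$ to the error. Hence there are unique solutions with $B_{\{i\}}=1$ and rational coefficients $B_S=B_S^0+\eta\dot B_S$. Write $B_{12}=B(\sigma_1,\sigma_2)$. Suppressing the arguments $a,b$, we have

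$$B_{12}P_{\theta_1+\theta_2}=R_2\langle\theta_1,\theta_2\rangle, \tag{7}$$

$$B_{123}P_{\theta_1+\theta_2+\theta_3}=\sum_{\rm cyc}B_{12}R_2\langle\theta_1+\theta_2,\theta_3\rangle+R_3\langle\theta_1,\theta_2,\theta_3\rangle. \tag{8}$$

In (7), $P_{\theta_1+\theta_2}$ is divisible by $k_1k_2$, and the right side is divisible by $k_1^2k_2^2$. The quotients reduce modulo $\eta$ to $-a_{12}b_{12}$ and $-\beta a_{12}b_{12}$. Therefore

$$B_{12}=k_1k_2(\beta+\eta\gamma),$$

where $\gamma(y_1,y_2;k_1,k_2)$ is symmetric, regular off $\Delta$, and a homogeneous polynomial of degree $n$ in $k_1,k_2$. By (8) and the codimension statement, $B_{123}$ is regular off the diagonals.

### 4.2 The resonance locus

Choose a local coordinate with $\Lambda=\partial_z^{\otimes2}$. Put

$$\nu=z_1-z_2,\qquad K=k_1+k_2,\qquad z=(k_1z_1+k_2z_2)/K,$$

and work where $K\ne0$. Then $\beta-\nu^{-2}$ is holomorphic.

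Take $a=b$ with $da\ne0$ in (7). Since $\beta a_{12}^2$ is a unit, $\rho=(\beta+\eta\gamma)^{-1}$ is holomorphic. Thus

$$\gamma=r_0\nu^{-4}+r_1\nu^{-3}+O(\nu^{-2}),\qquad r_i=r_i(z,k_1,k_2).$$

Let $Z$ be the nonreduced locus $\rho=0$. Its equation is $\nu^2=\eta(r_0+r_1\nu)$. Its ring of functions is free, with basis $1,\nu,\eta,\eta\nu$, over the functions of $z,k_1,k_2$.

By (7), $P_{\theta_1+\theta_2}=0$ on $Z$. Hence on $Z$

$$\theta_1+\theta_2=\theta_{\sigma_*},\qquad \sigma_*=\big(z+\eta(v_0+v_1\nu)/K,\ K\big)$$

for some functions $v_0,v_1$. Substitute $z_1=z+k_2\nu/K$ and $z_2=z-k_1\nu/K$, and put $C_n=K^{n+1}-k_1^{n+1}-k_2^{n+1}$. The coefficients of $\eta$ and $\eta\nu$ are

$$\frac{k_1k_2}{2K}r_0a''-C_n\,\phi a=v_0a', \tag{9}$$

$$\frac{k_1k_2}{K}\Big(\frac{r_1}2a''+\frac{k_2-k_1}{6K}r_0a'''+(k_1^n-k_2^n)(\phi a)'\Big)=v_1a'. \tag{10}$$

Jets of elements $a\in A$ are arbitrary. So (9) gives

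$$\phi a=g_2(z)a''+g_1(z)a',\qquad r_0=\frac{2KC_n}{k_1k_2}\,g_2.$$

The coefficient of $a'''$ in (10) now gives

$$g_2\big[(k_2-k_1)C_n+3k_1k_2(k_1^n-k_2^n)\big]=0.$$

In the bracket, $k_1^{n+1}k_2$ has coefficient $2-n$. Thus $g_2=0$ unless $n=2$. For $n=2$, using also the coefficient of $a''$, we find

$$r_0=6K^2g_2,\qquad r_1=-2(k_1^2-k_2^2)(g_2'+g_1). \tag{11}$$

### 4.3 Factorization and the linear term

Multiply (8) by $\rho$. The right side is then holomorphic where $y_3\ne y_1,y_2$. By the codimension statement, so is $\rho B_{123}$. Restrict to $Z$, apply (7) to $(\sigma_*,\sigma_3)$, and cancel a value of $P_{\theta_{\sigma_*}+\theta_3}$ that is not a zero divisor. This gives

$$\rho B_{123}\big|_Z=k_1k_2\,B(\sigma_*,\sigma_3). \tag{12}$$

Next write $B(\sigma,\sigma_3)=k_3s(\sigma)+O(k_3^2)$. Terms of (8) with $\theta_3$ as a separate argument are $O(k_3^2)$. Hence

$$B_{123}=k_3\big(s(\sigma_1)+s(\sigma_2)\big)B_{12}+O(k_3^2).$$

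By (12), $s(\sigma_1)+s(\sigma_2)=s(\sigma_*)$ on $Z$. Now

$$s(y,k)=k\beta(y,y_3)+\eta k^{n+1}\gamma(y,y_3;1,0).$$

So (9) holds with $a$ replaced by $\beta(\cdot,y_3)$ and $\phi a$ replaced by $\gamma(\cdot,y_3;1,0)$. After renaming variables,

$$\gamma(y_1,y_2;k_1,0)=k_1^n\big(g_2(z_1)\partial_{z_1}^2+g_1(z_1)\partial_{z_1}\big)\beta. \tag{13}$$

For $n=2$, the coefficient of $\nu^{-3}$ here is $-2k_1^2g_1$. Comparison with (11) gives $g_2'=0$.

Consequently $\dot R_1=0$ for $n\ne2$, and $\dot R_1=-2g_2k^2\Lambda(da,db)$ with constant $g_2$ for $n=2$. These identities hold globally because $Y$ is irreducible.

Subtracting a multiple of the order-two part of $R^1$ if $n=2$, we may assume $\dot R_1=0$ and choose $\phi=0$. Then $\gamma$ has at most a double pole by (7). It is divisible by $k_1k_2$ by (13) and symmetry. In particular, $\gamma=0$ if $n=1$.

### 4.4 The quadratic term

Let $n\ge2$. Now $\sigma_*=(z,K)$, and (12) says that $B_{123}$ and $B_{12}B(\sigma_*,\sigma_3)$ have the same polar part along $z_1=z_2$.

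Fix $z_3$ and general $k_i$, and write $z_{ij}=z_i-z_j$. Expand $B_{123}$ near $z_1=z_2=z_3$ into homogeneous rational functions of $z_{13},z_{23}$. Each has poles only on the three lines $z_{ij}=0$, of order at most two. Put $w=z-z_3$.

**The double pole.** Since $\Lambda$ has no zeros, $\alpha=(\gamma/\beta)|_\Delta$ belongs to $A[k_1,k_2]$. Along $z_{12}=0$, the degree $-4$ component of $B^0_{123}$ has the polar part of $k_1k_2k_3K/(\nu^2w^2)$. For $\dot B_{123}$ this polar part is multiplied by

$$\alpha_{12|3}=\alpha(k_1,k_2)+\alpha(k_1+k_2,k_3),$$

with $\alpha$ evaluated at $z_3$.

The degree $-4$ component of $\dot B_{123}-\alpha_{12|3}B^0_{123}$ has no pole on $z_{12}=0$. It therefore equals $C z_{13}^{-2}z_{23}^{-2}$ for a constant $C$. Its polar part on $z_{23}=0$ gives

$$Cz_{13}^{-2}\equiv(\alpha_{23|1}-\alpha_{12|3})\,k_1k_2k_3(k_2+k_3)\Big(z_{13}-\frac{k_2z_{23}}{k_2+k_3}\Big)^{-2}\pmod{z_{23}^2}.$$

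The term linear in $z_{23}$ forces $\alpha_{23|1}=\alpha_{12|3}$. Differentiate this equation in $k_3$ at zero, and integrate in $k_2$ using $\alpha(k_1,0)=0$. The result is

$$\alpha=h\cdot(K^n-k_1^n-k_2^n),\qquad h\in A.$$

Apply $f\mapsto f+\eta\,\partial^{n-2}p_h$ and rescale the $\epsilon_i$ to restore $B_{\{i\}}=1$. This adds

$$\beta\cdot\big[K^{n-1}(k_1h(y_1)+k_2h(y_2))-k_1^nh(y_1)-k_2^nh(y_2)\big]$$

to $\gamma$. The inverse transformation thus makes $\alpha=0$.

**The simple pole.** Now $\dot B_{12}=\mu(k_1,k_2)/\nu+O(1)$. At each point, $\mu$ is antisymmetric, homogeneous of degree $n+2$, and divisible by $k_1^2k_2^2$. Along $z_{12}=0$, the degree $-3$ component $H$ of $\dot B_{123}$ has the polar part of

$$\frac{Kk_3\,\mu(k_1,k_2)}{\nu w^2}+\frac{k_1k_2\,\mu(K,k_3)}{\nu^2w}.$$

Let $l=\sum l_iz_i$ with $\sum l_i=0$. Then $l=-l_3w+(l_1k_2-l_2k_1)\nu/K$. The form $w\,d\nu-\nu\,dw=z_{23}\,dz_{12}-z_{12}\,dz_{23}$ is invariant under cyclic permutations. The residue theorem for $lH\,(w\,d\nu-\nu\,dw)$ on $\mathbb P^1$ gives

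$$\sum_{\rm cyc}\Big[-l_3k_3(k_1+k_2)\mu(k_1,k_2)+\frac{k_1k_2(l_1k_2-l_2k_1)}{k_1+k_2}\mu(k_1+k_2,k_3)\Big]=0.$$

Write $\mu(k,k_3)=\mu_2k^nk_3^2+O(k_3^3)$. By Euler's identity, the coefficient of $k_3^2$ is

$$(n+1)l_3\,\mu(k_1,k_2)+\mu_2k_1k_2\big[(l_1k_2-l_2k_1)K^{n-1}-l_1k_2^n+l_2k_1^n\big]=0.$$

Taking $l=z_1-z_2$ gives $\mu_2(K^n-k_1^n-k_2^n)=0$, so $\mu_2=0$. Taking $l_3\ne0$ then gives $\mu=0$.

**The regular part.** We now have $\gamma=k_1k_2Q_2$ with $Q_2$ a regular symmetric symbol of order $n-2$. The corresponding quadratic transformation $f\mapsto f-\eta Q$ makes $\gamma=0$.

For every $n\ge1$ we have reached $\phi=\gamma=0$. By (7), $\dot R_2=0$.

### 4.5 Higher terms

Suppose $\dot R_j=0$ for $j<m$, where $m\ge3$. Apply Lemma 2 to the $m$-wave solution of $R^0$. It gives

$$\dot R_m(a,b)=-Q_m\sum_{i<j}k_ik_j\,a_{ij}b_{ij}$$

with $Q_m$ rational and symmetric. By the codimension statement after (6), $Q_m$ is regular. It has order $n-2$, and so vanishes if $n=1$. The transformation $f\mapsto f-\eta Q$ with symbol $Q_m$ removes $\dot R_m$ and preserves lower degrees. Induction on $m$ proves Proposition 1, and with it Theorem B. ∎

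## 5. Period loci

Let $C$ be a smooth connected projective curve and $L$ a very ample line bundle. Put $V=H^0(L)$. Assume $L$ is *quadratically normal*, meaning that $S^2V\to H^0(L^2)$ is onto. Then $T=H^0(L^2)^*\subset S^2V^*$ is spanned by the tensors $\xi^2=\xi\otimes\xi$, where $\xi$ runs over the cone on $C$.

### 5.1 Germs generated by a kernel

Let $\beta$ be a symmetric section of $(L\boxtimes L)(2\Delta)$. Its leading coefficient $\Lambda$ lies in $H^0(L^2K_C^{-2})$. The path sums (4) make sense with $\beta_{ij}=\beta(\xi_i,\xi_j)$.

Say that a smooth germ $(X,0)\subset S^2V^*$ is *generated by $\beta$* if $T_0X=T$ and $X$ contains all path sums with general $\xi_i$.

There is at most one such germ. Indeed, suppose a function on $X$ vanishes on all these path sums, and its lowest term has degree $N$. The coefficient of $\epsilon_1\cdots\epsilon_N$ is the polarization of that term at $(\xi_1^2,\dots,\xi_N^2)$. Since the $\xi^2$ span $T$, the term is zero. Apply this to the equations of a second germ.

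Path sums arise from the following equations, for distinct indices:

$$\nabla_i\tau=\xi_i^2,\qquad\nabla_i\xi_j=\beta_{ij}\xi_i,\qquad\nabla_i\beta_{jl}=\beta_{ij}\beta_{il}. \tag{14}$$

Here $\nabla_i$ inserts the vertex $i$ into a path in every possible position. Hence

$$(1+\epsilon_N\nabla_N)\cdots(1+\epsilon_1\nabla_1)\tau=\tau+\tau_\beta. \tag{15}$$

### 5.2 Definition of period loci

Let $0\ne\Lambda\in H^0(L^2K_C^{-2})$, with zero scheme $\mathfrak d$. Let $\widetilde C\to C\setminus\mathfrak d$ be the double cover, possibly disconnected, on which $\sqrt\Lambda$ is defined. We regard $s\in V$ as the odd differential $s/\sqrt\Lambda$.

Consider closed smooth odd one-forms on $\widetilde C$ which near $\mathfrak d$ equal $s/\sqrt\Lambda$, with $s$ a local holomorphic section of $L$. Let $\mathcal H$ be their quotient by the differentials of odd functions which near $\mathfrak d$ equal $u\sqrt\Lambda$, with $u$ a local holomorphic section of $K_CL^{-1}$. By Stokes' theorem, $\int\omega\wedge\omega'$ descends to $\mathcal H$.

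Taking the $(0,1)$-part maps $\mathcal H$ to $H^1(K_CL^{-1})=V^*$, and the kernel is the image of $V$. The map is onto because the obstruction lies in $H^1(L)$. This group vanishes unless $L\cong K_C$, and in that case the obstruction vanishes by Stokes' theorem. By Serre duality, $\mathcal H$ is symplectic and $V$ is a Lagrangian subspace.

Now deform $C$ together with the embedding of the fixed scheme $\mathfrak d$. Equivalently, mark the points of $\mathfrak d$ and the corresponding jets of local coordinates. The deformation space $\mathcal M$ is smooth, with tangent space

$$H^1(K_C^{-1}(-\mathfrak d))=H^0(L^2)^*=T.$$

The square root $L$ of $K_C^2(\mathfrak d)$, and the section $\Lambda$, deform with these data.

A smooth trivialization of the family, holomorphic near $\mathfrak d$ and equal to the identity on $\mathfrak d$, identifies the spaces $\mathcal H$. The identification is independent of the trivialization by Cartan's formula: contracting $s/\sqrt\Lambda$ with a vector field vanishing on $\mathfrak d$ gives a function $u\sqrt\Lambda$.

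The varying subspaces $V$ define a map from $\mathcal M$ to the Lagrangian Grassmannian of $\mathcal H$. It is holomorphic, because classes are determined by periods and finitely many expansion coefficients of primitives at $\mathfrak d$. Its image germ is the **period locus** of $(C,L,\Lambda)$.

For $L=K_C$ this is the Jacobian locus. For a connected cover with $\mathfrak d$ reduced or empty it is a Prym locus. Multiple zeros introduce meromorphic differentials, as in the Whitham hierarchy.

**Proposition 3.** Every $\beta$ generates a germ. It is symplectically equivalent to $T$ if $\Lambda=0$, and to the period locus of $(C,L,\Lambda)$ otherwise.

*Proof.* Kernels with equal leading coefficients differ by an element of $S^2V$, and the zero kernel generates $T$. By (5), it suffices to show that the period locus is generated by some kernel with leading coefficient $\Lambda$.

Fix a Lagrangian complement $F$ to $V$ in $\mathcal H$. On a nearby curve, let $\omega_a$ be the differential from $H^0(L)$ whose class lies in $a+F$, for $a\in V$. The period matrix is $\tau(a,b)=\langle\omega_a,b\rangle$.

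Take $y\in\widetilde C$ with a local coordinate $z$ centred at $y$. By Riemann–Roch there is an odd differential with principal part $dz/z^2$ at $y$ that comes from a section of $L$ holomorphic away from the image of $y$. It has no residue at $y$, so it has a class in $\mathcal H$. Let $\psi_y$ be the unique such differential with class in $F$. After a constant rescaling of the pairing, the residue theorem gives

$$\langle\psi_y,\omega_b\rangle=\omega_b(y),\qquad 0=\langle\psi_y,\psi_{y'}\rangle=\psi_{y'}(y)-\psi_y(y').$$

Thus $\psi$ is symmetric. Multiplied by $\sqrt\Lambda$ in each variable, it defines a section $\beta$ of $(L\boxtimes L)(2\Delta)$ with leading coefficient $\Lambda$. It extends over $\mathfrak d\times\mathfrak d$ by Hartogs' theorem.

The Schiffer variation at $y$ reglues a disc by $z^*=z-\epsilon/z$. If a differential $\omega$ is holomorphic in $z^*$, its $\epsilon$-derivative at zero has principal part $\omega(y)\,dz/z^2$. The normalizations therefore give

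$$\dot\omega_a=\omega_a(y)\psi_y,\qquad\dot\psi_{y'}=\psi_{y'}(y)\psi_y,\qquad\dot\tau(a,b)=\omega_a(y)\omega_b(y).$$

These are equations (14). The last one shows that the period map is an immersion with tangent space $T$. Simultaneous Schiffer variations at distinct points, together with (15), show that its image contains the path sums. ∎

### 5.3 Proof of Theorem A(d)

Let $C$ be the smooth completion of $Y$, and let $L=\mathcal O(r(C\setminus Y))$. For large $r$, the bundle $L$ is very ample and quadratically normal, and $\beta$ is a section of $(L\boxtimes L)(2\Delta)$. The spaces $V=H^0(L)$ exhaust $A$.

By §2.2, every equation of the germ generated by $\beta$ vanishes on the formal map $p\mapsto R(p)|_{V\times V}$. The differential of this map is the surjection $A^*\to H^0(L^2)^*$. It is therefore a formal submersion onto that germ, and Proposition 3 applies. ∎

## 6. Proof of Theorem C

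We use the following classical facts.

- A line bundle of degree at least $2g+1$ is normally generated (Castelnuovo, Mumford). In degree at least $2g+2$, the embedded curve is cut out by quadrics (Saint-Donat, Fujita).
- A canonical curve of Clifford index at least two is projectively normal and cut out by quadrics (Noether, Petri).
- A very ample bundle $N$ with $\deg N\ge2g+1-2h^1(N)-\operatorname{Cliff}(C)$ is normally generated [GL].

If $\operatorname{Cliff}(C)\ge3$, the last statement applies to $K_C(-y-y')$, which is very ample and has $h^1=1$. Thus, under either hypothesis of Theorem C, we have $n\ge4$, the curves are cut out by quadrics, and both $L$ and $L(-y-y')$ are quadratically normal.

**Constructing the kernel.** Let $\xi,\zeta$ be nonzero vectors of the cone on $C_x$, over distinct points $y,y'$. Write their tangent planes as $\langle\xi,\xi'\rangle$ and $\langle\zeta,\zeta'\rangle$. Extend $\xi,\zeta$ to local sections of the family of cones. Then $\xi^2$ and $\zeta^2$ are vector fields on $X$.

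Let $u$ be the derivative of $\zeta$ along $\xi^2$, and $v$ the derivative of $\xi$ along $\zeta^2$. The Lie bracket of the two fields is tangent to $X$, so in symmetric products

$$\zeta u-\xi v\in T_xX=H^0(L^2)^*.$$

This functional kills $S^2H^0(L(-y-y'))$, hence kills $H^0(L^2(-2y-2y'))$. It therefore lies in $\langle\xi^2,\xi\xi',\zeta^2,\zeta\zeta'\rangle$. Unique factorization of quadratic forms gives

$$u\equiv\beta(\xi,\zeta)\,\xi\pmod{\langle\zeta,\zeta'\rangle} \tag{16}$$

for a scalar $\beta(\xi,\zeta)$.

Let $\Phi$ be a local equation of $X$. Differentiating $d\Phi(\zeta^2)=0$ along $\xi^2$ gives

$$d^2\Phi(\xi^2,\zeta^2)+2\beta(\xi,\zeta)\,d\Phi(\xi\zeta)=0.$$

The quadrics $d\Phi$ cut out $C_x$, so no secant or tangent line lies in all of them. Hence $\beta$ is symmetric and holomorphic off the diagonal, with at most a double pole on it. It is a section of $(L_x\boxtimes L_x)(2\Delta)$, depending holomorphically on $x$.

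**Deriving (14).** By (16), the vector $(\xi^2,\beta(\xi,\zeta)\xi)$ is tangent at $(x,\zeta)$ to the total space of the cones. So the first two equations of (14) define a derivation $\nabla_i$ on functions of $\tau\in X$ and of cone points $\xi_j$, $j\ne i$. Symmetry of $\beta$ gives $[\nabla_1,\nabla_2]\tau=0$. Consequently

$$[\nabla_1,\nabla_2]\xi_3=(\nabla_1\beta_{23}-\beta_{12}\beta_{13})\xi_2-(\nabla_2\beta_{13}-\beta_{12}\beta_{23})\xi_1$$

is tangent to the fixed cone at $\xi_3$. Since $n\ge4$ and the curve is nondegenerate, $\xi_1,\xi_2,\xi_3,\xi_3'$ are independent for general points. Both coefficients vanish, which is the third equation of (14).

**Conclusion.** By (15), the germ of $X$ at $x$, translated to the origin, is generated by $\beta$. Proposition 3 gives the first assertion.

For canonical curves, $\Lambda$ is a constant on $C_x$, and if it is nonzero the period locus is the Jacobian locus. If some germ of $X$ is equivalent to a linear space, the curves are isomorphic over an open set, hence over all of the connected manifold $X$. This proves the last assertion. ∎
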